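# The Complexity of Blind Identification of Linear Dynamical Systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** Blind identification asks for the parameters of a linear dynamical system whose inputs are independent, non-Gaussian and never observed. It has been studied for over forty years in signal processing and econometrics, mostly through identifiability theorems and asymptotics. We determine its worst-case complexity up to the constant in the exponent. A system with $p$ inputs, whose dimensions and condition numbers are at most $\Lambda$, can be learned from one output trajectory with $\Lambda^{O(\log p)}$ samples and time, and $\Lambda^{\Omega(\log p)}$ samples are necessary. Our algorithm allows a hidden state, unknown Gaussian noise, unit roots, arbitrary zeros, and more inputs than outputs. It runs in polynomial time if the system is well conditioned at a single frequency, or if its input directions satisfy a generic condition.

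## 1 Introduction

A linear dynamical system turns inputs $u_t\in\mathbb R^p$ into outputs $y_t\in\mathbb R^m$ through a hidden state $x_t\in\mathbb R^n$:
$$x_{t+1}=Ax_t+Bu_t+w_t,\qquad y_t=Cx_t+Du_t+z_t .$$
The terms $w_t,z_t$ are noise. When inputs and outputs are both recorded, every marginally stable system with well-conditioned observability and controllability matrices can be learned in polynomial time [BLMY23].

*What if the inputs are not recorded?* This is the situation of a microphone array listening to several speakers, a receiver with no training sequence, or an economist looking for the shocks behind a set of time series. With Gaussian inputs the parameters are not identifiable, because many systems share a spectral density. The classical remedy is to assume that the inputs are independent and non-Gaussian. The resulting problem is known as blind system identification, convolutive independent component analysis (ICA), or estimation of a structural VARMA model.

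### 1.1 Previous Work

The guarantees we are aware of have at least one of three limitations.

1. **Asymptotics or exact statistics.** Lii and Rosenblatt [LR82] estimated scalar filters consistently from higher-order spectra. Identification and asymptotic theory are available for square stationary VARMA models [GMR20, Vel23]. Algebraic methods recover a system from its exact cumulants under rank conditions [GIM89], in some cases with more inputs than outputs [YP08, VSD17]. These works do not bound the number of samples needed as the dimension grows.

2. **Special structure.** Polynomial-time algorithms are known for static ICA, which has no dynamics [FJK96, AGMS12, GVX14]. Tang, Zhang, Han and Wu [TZHW26] give finite-sample bounds for cumulant estimators of autoregressive and moving-average models, assuming that the estimating equations are stable.

3. **Nonconvex optimization.** Huang and Anandkumar [HA15] decompose a shift-invariant cumulant tensor by alternating minimization. Poe, Tadipatri, Haeffele and Vidal [PTHV26] assume sparse inputs in place of independent ones. They show that the global optimum of a nonconvex program identifies a noiseless, fully observed system. They leave general systems, noise, overcomplete inputs and a non-asymptotic analysis for future work.

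This leaves a basic question:

> *How many observations, and how much computation, does it take to learn a linear dynamical system from its outputs alone?*

### 1.2 Our Assumptions

**Dynamics.** We assume marginal stability, observability and controllability, as one does when the inputs are known. We do not restrict the zeros of the transfer function.

**Inputs.** The inputs must be non-Gaussian, and they must act on the system in different ways. The simplest version of the second condition is that $\binom BD$ has full column rank. This already permits $p=n+m$ inputs, even with a single output. More generally, we only need some fixed tensor power of the columns to be linearly independent.

One parameter $\Lambda$ bounds the dimensions, the noise level and the conditioning of all these assumptions (Definition 4.1).

### 1.3 Our Results

**Theorem 1.1** (informal, see Theorem 6.1). *The matrices $A,B,C,D$ can be learned to error $\epsilon$, up to the symmetries of the model, from one output trajectory with $\Lambda^{O(\log 2p)}\epsilon^{-O(1)}$ samples and time. The bound improves to $(\Lambda/\epsilon)^{O(1)}$ if some point of the unit circle is robustly not a zero of the system, or if, robustly, no single input has a zero at the origin.*

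The first condition concerns just one frequency, which the algorithm does not need to know. The second is generic for any number of inputs. Without such a condition, the logarithm in the exponent cannot be removed.

**Theorem 1.2** (informal, see Theorem 10.1). *Every estimator needs $\Lambda^{\Omega(\log p)}$ observations to reach constant error. This holds even when $m=p$, $D=I$ and $A$ is nilpotent.*

Thus hiding the inputs has a superpolynomial cost, and that cost is quasi-polynomial. We have not optimized the constants in the exponents.

## 2 Related Work

**Filtering out the state.** Regressing future outputs on past outputs is the basis of subspace identification; see [TP19] for finite-sample bounds. With known inputs, [SBR19] and [BLMY23] handle marginal stability by subtracting a learned combination of past outputs, which preserves the first Markov parameters. We use this device, together with the form of the conditioning assumptions and the bound on matrix powers in [BLMY23]. To estimate cumulants we need the stronger conclusion that the residual is close to a short moving average. Geiger et al. [GZG+15] used residuals and ICA to prove identifiability results for autoregressions with hidden components.

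**Growth factors and mixtures.** Our main conditioning bound adapts the determinant recursion in Wilkinson's analysis of complete pivoting [Wil61]. Quasi-polynomial growth is now known to occur in that setting too [SU26]. Our lower bound uses the link between Poisson sources and Gaussian mixtures due to Anderson et al. [ABG+14], who derived exponential lower bounds for low-dimensional underdetermined ICA. Our instances must also keep every condition number polynomial.

## 3 Technical Overview

**Reducing to a moving average.** The outputs may grow with time, so their empirical cumulants need not converge. We add white noise to the outputs and regress a window of the future on the past. The added noise makes the best linear predictor forget at an inverse-polynomial rate, wherever the zeros lie. The residual is then $\eta$-close to a moving average of length $\Lambda^{O(1)}\log(1/\eta)$.

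**Separating the shifts.** The cumulants of a moving average are weighted sums of tensor powers of all time shifts of its impulse responses. We can decompose them if these powers are robustly linearly independent. Ordering the shifts by starting time shows that they are independent, but gives an exponentially small bound.

We instead pass to the frequency domain, where the Gram matrix is an average of entrywise products of two positive semidefinite matrices. Either factor may be nearly singular. However, causality implies that each of their $j\times j$ principal minors has geometric mean at least $\Lambda^{-O(j)}$. Applying this to the $j$ largest coefficients of a near-dependence loses a factor $\Lambda^{O(1/j)}$ at step $j$. The harmonic sum gives $\Lambda^{O(\log p)}$.

**The lower bound.** Under Gaussian noise, a Poisson source can be imitated by sources whose responses lie on a line through its own. We choose the line so that these responses begin one step earlier, in a new output coordinate. We keep one of them and imitate the others recursively, which makes $D=I$. With suitable interpolation nodes, $e^{O(L)}$ sources suffice for error $\Lambda^{-\Omega(L)}$.

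## 4 Formal Setup

Semicolons denote vertical stacking. Let
$$O_s=(C;CA;\dots;CA^{s-1}),\qquad Q_s=(B,AB,\dots,A^{s-1}B).$$
The Markov parameters are $X_0=D$ and $X_j=CA^{j-1}B$. Let $\theta_i=(b_i;d_i)$ be the $i$th column of $(B;D)$.

Fix integer constants $\ell\ge1$, $\nu=2\ell+2$ and $r>2\nu$. All implied constants may depend on them.

**Definition 4.1.** Let $\Lambda\ge\max(2,m,n,p,s)$. A system is *$\Lambda$-regular* if the following hold.

- **(A1)** The spectral radius of $A$ is at most $1$.
- **(A2)** $\|B\|,\|O_{2s}\|\le\Lambda$ and $\sigma_n(O_s),\sigma_n(Q_s)\ge1/\Lambda$.
- **(A3)** $\|d_i\|=1$ for all $i$, and $\|\sum_ic_i\theta_i^{\otimes\ell}\|\ge\|c\|/\Lambda$ for all $c\in\mathbb R^p$.
- **(A4)** The $u_{t,i}$ are independent and centered, with laws depending only on $i$. They satisfy $\mathbb Eu_{t,i}^2\ge1/\Lambda$ and $\mathbb Eu_{t,i}^{2r}\le\Lambda$. Their cumulants $\kappa_{j,i}$ satisfy $\max_{2\nu<j\le r}|\kappa_{j,i}|\ge1/\Lambda$.
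- **(A5)** The pairs $(w_t,z_t)$ are i.i.d. centered Gaussians with covariance at most $\Lambda I$, and $\mathbb E\|x_0\|^2\le\Lambda$. The inputs, the noise and $x_0$ are independent.

Neither the scale nor the dating of a hidden input is identifiable, and $\|d_i\|=1$ fixes both. Every centered non-Gaussian law with all moments satisfies (A4) for some $r$ and $\Lambda$, because it has infinitely many nonzero cumulants [Mar39]. This includes sparse Bernoulli–Gaussian inputs.

The learner knows $m,n,p,s,\Lambda,\ell,r$ and sees only the outputs. We count operations in real arithmetic.

**Definition 4.2.** An estimate is *$\epsilon$-accurate* if, for some invertible $U$ and signed permutation matrix $W$,
$$\|A-U^{-1}\hat AU\|,\ \|B-U^{-1}\hat BW\|,\ \|C-\hat CU\|,\ \|D-\hat DW\|\le\epsilon .$$

Either of the following optional conditions will give polynomial bounds.

- **(Z1)** For some $|\zeta_0|=1$ and all complex $v$, we have $\left\|\begin{pmatrix}A-\zeta_0I&B\\C&D\end{pmatrix}v\right\|\ge\|v\|/\Lambda$.
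- **(Z2)** Every $\theta_i$ has distance at least $1/\Lambda$ from the range of $(A;C)$.

The range in (Z2) has codimension at least $m$. So an inverse-polynomial Gaussian perturbation of the $\theta_i$ puts them at inverse-polynomial distance from it with high probability.

## 5 Preliminaries

We write $P$ for a quantity $\Lambda^{O(1)}$ that may change from line to line, and we set $k=2s$. For $j\le s$, the matrix $O_sA^j$ is a submatrix of $O_{2s}$, so $\|A^j\|\le\Lambda^2$. Hence $\|A^j\|\le P$ for $j\le k$.

**Fact 5.1** ([BLMY23]). *Under (A1), $\|A^t\|\le n(2(1+\|A\|)t)^n$ for $t\ge1$.*

**Fact 5.2** (Schur). *The entrywise product of positive semidefinite matrices satisfies $G\circ G'\succeq\lambda_{\min}(G)\operatorname{diag}(G')$.*

We also need the stability of tensor decomposition by simultaneous diagonalization.

**Theorem 5.3** ([BCMV14, Theorem 2.3]; see also [GVX14]). *Let $\mathcal T=\sum_{i=1}^Ra_i\otimes a_i\otimes\psi_i$ with $R\ge2$, where all dimensions and vector norms are at most $\Theta$. Suppose that $\sigma_R(a_1,\dots,a_R)\ge1/\Theta$ and $\operatorname{dist}(\psi_i,\mathbb R\psi_j)\ge1/\Theta$ for $i\ne j$. Given $R$, and $\mathcal T$ to entrywise error $(\epsilon/\Theta)^{O(1)}$, one can recover all rank-one terms to error $\epsilon$ in time $(\Theta/\epsilon)^{O(1)}$ with probability $0.99$.*

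For $0\le j\le k$, define
$$\Phi_j(b;d)=(0;\dots;0;d;Cb;\dots;CA^{j-1}b)\in\mathbb R^{m(k+1)}.$$
Then $\Phi_j\theta_i$ is the response of $(y_0;\dots;y_k)$ to a unit impulse in input $i$ at time $k-j$. Let $\Pi$ be the orthogonal projection onto the orthogonal complement of the range of $O_{k+1}$. Define sequences $g_i$ by
$$g_i(j)=\Pi\Phi_j\theta_i\quad(0\le j\le k),\qquad g_i(j)=0\quad\text{otherwise}.$$
The shift of a sequence is $(S^\tau g)(t)=g(t-\tau)$.

## 6 Algorithm

The algorithm has parameters $\eta,N,T$, which are chosen in the analysis. Put $q=N+k$.

> **Algorithm 1 (Blind identification).** *Input:* $y_0,\dots,y_{T+q-1}$.
>
> 1. Add an independent $\mathcal N(0,I)$ vector to each $y_t$.
> 2. By least squares over $0\le t<T$, regress $Y_t=(y_{t+N};\dots;y_{t+q})$ on $(y_t;\dots;y_{t+N-1})$. Call the residuals $\hat Z_t$.
> 3. Clip the coordinates of $\hat Z_t$ at $\pm\eta^{-1/(2r)}$. Estimate the joint cumulants of orders $2\nu+1,\dots,r$ from empirical moments.
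> 4. Arrange the cumulants cyclically and decompose them using Theorem 5.3.
> 5. Keep the components that start at time zero, read off the Markov parameters, and apply the Ho–Kalman procedure.

Section 9 gives the details of steps 3–5.

**Theorem 6.1.** *Let the system be $\Lambda$-regular and let $0<\epsilon<1$. Algorithm 1 returns an $\epsilon$-accurate estimate with probability at least $0.9$, using $\Lambda^{O(\log2p)}\epsilon^{-O(1)}$ observations and time. Under (Z1) or (Z2), $(\Lambda/\epsilon)^{O(1)}$ observations and time suffice.*

## 7 Analysis of the Regression

In this section $y_t$ includes the noise added in step 1. Let $\xi_t$ collect the standardized inputs, standard Gaussians generating $(w_t,z_t)$, and the added noise. The $\xi_t$ are i.i.d. with identity covariance, and
$$x_{t+1}=Ax_t+\mathbf B\xi_t,\qquad y_t=Cx_t+\mathbf D\xi_t,\qquad\|\mathbf B\|,\|\mathbf D\|\le P.$$
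One block of $\mathbf B^\top f+\mathbf D^\top\alpha$ is $\alpha$. Another is $B^\top f+D^\top\alpha$ scaled by the standard deviations of the inputs. Therefore
$$\|\alpha\|+\|B^\top f\|\le P\|\mathbf B^\top f+\mathbf D^\top\alpha\|.\tag{1}$$
Write $\Xi_t=(\xi_t;\dots;\xi_{t+q})$. Let $\operatorname{avg}$ denote the average over $0\le t<T$, and let $|f|_x^2=\operatorname{avg}(f\cdot x_t)^2$.

**Lemma 7.1** (Empirical covariances). *Let $0<\delta<1$ and $T\ge(\Lambda q/\delta)^{O(1)}$. With probability $0.98$, for all $f$ and $\beta$,*
$$\|\operatorname{avg}\Xi_t\Xi_t^\top-I\|\le\delta,\qquad|\operatorname{avg}(f\cdot x_t)(\beta\cdot\Xi_t)|\le\delta|f|_x\|\beta\|,\qquad\|f\|\le P|f|_x.$$

*Proof.* The first bound follows from Chebyshev's inequality applied entrywise, since terms more than $q$ apart are independent.

Fix a coordinate $\xi'_t$ of $\Xi_t$. Put $M_t=\sum_{i<t}x_i\xi_i'$ and $V_t=I+\sum_{i<t}x_ix_i^\top$. Given $x_0,\dots,x_t$ and $M_t$, the variable $\xi'_t$ has mean zero and variance one. As in [LW82],
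$$\mathbb E\,M_{t+1}^\top V_{t+1}^{-1}M_{t+1}\le\mathbb E\,M_t^\top V_t^{-1}M_t+\mathbb E\,x_t^\top V_{t+1}^{-1}x_t .$$
Also $x_t^\top V_{t+1}^{-1}x_t=1-\det V_t/\det V_{t+1}\le\log(\det V_{t+1}/\det V_t)$. Summing and using Fact 5.1 gives
$$\mathbb E\|V_T^{-1/2}M_T\|^2\le n\log\Big(1+\sum_{t<T}\mathbb E\|x_t\|^2\Big)\le P\log T.$$
Sum over the coordinates of $\Xi_t$ and apply Markov's inequality. With probability $0.99$, we have both the first bound and
$$|\operatorname{avg}(f\cdot x_t)(\beta\cdot\Xi_t)|\le\delta(|f|_x^2+\|f\|^2)^{1/2}\|\beta\|\quad\text{for all }f,\beta.\tag{2}$$
Require the same two bounds with $T-s$ in place of $T$.

By controllability, $f\cdot x_{t+s}=f'\cdot x_t+\beta\cdot\Xi_t$ with $\|f'\|\le P\|f\|$ and $\|\beta\|\ge\|f\|/P$. Its mean square over $t<T-s$ is therefore at least $(1-2\delta)\|\beta\|^2-\delta\|f'\|^2$. We may assume that $\delta\le1/P$, so the third bound follows. Substituting it into (2) and shrinking $\delta$ by a factor $P$ gives the second. ∎

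**Proposition 7.2** (The residual is almost a moving average). *Let $0<\eta<1/2$. For a suitable $N\le P\log(1/\eta)$ and every $T\ge(\Lambda/\eta)^{O(1)}$, there is a deterministic matrix $\mathbf H$ with $\|\mathbf H\|_F\le P$ such that $Z_t=\mathbf H\Xi_t$ has the following properties.*

*(a) $Z_t$ equals $\sum_i\sum_{j=0}^qh_i(j)u_{t+q-j,i}$ plus a Gaussian process independent of the inputs, where $\|h_i\|\le P$.*

*(b) $h_i(j)=\Phi_j\theta_i$ for $0\le j\le k$, and $\Pi h_i(j)=g_i(j)$ for all $j$.*

*(c) With probability $0.98$, $\operatorname{avg}\|\hat Z_t-Z_t\|^2\le\eta^2$.*

*Proof.* **A dual control problem.** Given $f_0\in\mathbb R^n$ and controls $\alpha_0,\dots,\alpha_{N-1}\in\mathbb R^m$, set
$$f_{j+1}=A^\top f_j+C^\top\alpha_j,\qquad\beta_j=\mathbf B^\top f_j+\mathbf D^\top\alpha_j .$$
The system equations telescope to
$$f_0\cdot x_{t+N}+\sum_{j<N}\alpha_j\cdot y_{t+N-1-j}=f_N\cdot x_t+\sum_{j<N}\beta_j\cdot\xi_{t+N-1-j}.\tag{3}$$
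Call $\sum_j\|\beta_j\|^2$ the cost. We need two facts about it.

First, $f_s=(A^s)^\top f_0+O_s^\top(\alpha_{s-1};\dots;\alpha_0)$. So we can steer any $f$ to any $f'$ in $s$ steps at cost at most $P(\|f\|^2+\|f'\|^2)$.

Second, for $i<s$, the vector $(A^iB)^\top f_j$ differs from $B^\top f_{j+i}$ by a linear function of $\alpha_j,\dots,\alpha_{j+i-1}$ of norm at most $P$. Controllability and (1) then give $\|f_j\|^2\le P\sum_{i<s}\|\beta_{j+i}\|^2$.

**Exponential forgetting.** Let $\alpha^*(f)$ minimize the cost subject to $f_0=f$ and $f_N=0$. It is unique by (1), and linear in $f$. Let $\mathcal E_j=\sum_{i\ge j}\|\beta_i^*\|^2$. For $j\le N-s$, optimality and the two facts give
$$\mathcal E_j\le P\|f_j^*\|^2\le P(\mathcal E_j-\mathcal E_{j+s}).$$
Thus $\mathcal E_0\le P\|f\|^2$ and $\mathcal E_{j+s}\le(1-1/P)\mathcal E_j$. This is a quantitative form of the classical stability of the Kalman filter. Given $\delta\le1/4$, choose $N$ to be a multiple of $s$ of size $P\log(1/\delta)$, so that $\mathcal E_{N-s}\le\delta^2\|f\|^2$.

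Consider any control $\alpha'$ that starts from $0$, and let $f'$ be its final state. Let $\alpha''$ vanish until time $N-s$ and then steer $0$ to $f'$. The difference $\alpha'-\alpha''$ is a feasible variation of $\alpha^*$, so $\langle\beta^*,\beta'-\beta''\rangle=0$. Since $\beta''$ is supported on the last $s$ steps,
$$|\langle\beta^*,\beta'\rangle|\le P\delta\|f\|\|f'\|.\tag{4}$$

**The process $Z_t$.** Define $e_t\in\mathbb R^n$ by letting $f\cdot e_t$ be either side of (3) for the control $\alpha^*(f)$. Then $e_t$ is a linear function of $\xi_t,\dots,\xi_{t+N-1}$ of norm at most $P$. Also $x_{t+N}-e_t$ is a linear function of the regressors. Set
$$Z_t=(Y_t-O_{k+1}x_{t+N})+O_{k+1}e_t.$$
The first term is the response to $\xi_{t+N},\dots,\xi_{t+q}$, and $\Pi$ annihilates the second. This proves the bound on $\mathbf H$, and also (a) and (b).

**Least squares.** Since $Y_t-Z_t$ is linear in the regressors, each coordinate of $Z-\hat Z$ is the projection of that coordinate of $Z$ onto the span of the regressors in $\mathbb R^T$. By (3) with $f_0=0$, every element of this span has the form $\rho_t=f'\cdot x_t+\beta'\cdot\Xi_t$, where $\beta'$ is padded with zeros. Lemma 7.1 gives
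$$\operatorname{avg}\rho_t^2\ge\tfrac12(|f'|_x^2+\|\beta'\|^2).$$
A coordinate $\beta\cdot\Xi_t$ of $Z_t$ has $\|\beta\|\le P$. Applying (4) to the corresponding row $f$ of $O_{k+1}$ gives $|\beta\cdot\beta'|\le P\delta\|f'\|$. By Lemma 7.1 again,
$$|\operatorname{avg}(\beta\cdot\Xi_t)\rho_t|\le P\delta(|f'|_x+\|\beta'\|).$$
So the projection has root mean square at most $P\delta$. Taking $\delta=\eta/P$ proves (c). ∎

## 8 Independence of the Shifted Responses

Let $\zeta,\omega$ range over the unit circle, and let $\mathbb E_\zeta$ be the uniform average. For $j\ge1$, define the $p\times p$ matrix
$$R_j(\zeta)_{ab}=\sum_{\tau\in\mathbb Z}\langle g_a,S^\tau g_b\rangle^j\zeta^{-\tau}.$$
Comparing Fourier coefficients gives
$$R_{j+j'}(\omega)=\mathbb E_\zeta\,R_j(\zeta)\circ R_{j'}(\omega/\zeta).\tag{5}$$
Let $F_j(\zeta)$ be the matrix polynomial whose $i$th column has one block for each $(t_2,\dots,t_j)\in\{-k,\dots,k\}^{j-1}$, namely
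$$\sum_{t=0}^k\zeta^t\,g_i(t)\otimes g_i(t+t_2)\otimes\dots\otimes g_i(t+t_j).$$
Expanding the inner products shows that $R_j=F_j^*F_j$. We have $\|g_i\|\le P$, so $\|F_j(\zeta)\|\le P$ for $j\le\nu$.

The quantity that governs the algorithm is
$$\sigma^2=\min\{1,\ \min_\omega\lambda_{\min}(R_\nu(\omega))\}.$$

**Lemma 8.1.** *We have $\|g_i(0)\|\ge1/P$, and the Gram matrix of the $g_i^{\otimes\ell}$ is at least $I/P$.*

*Proof.* Suppose the first $s$ blocks of $v$ vanish, and write $\Pi v=v-O_{k+1}x$. Then $\|O_sx\|\le\|\Pi v\|$, so $\|v\|\le P\|\Pi v\|$.

Taking $v=\Phi_0\theta_i$ proves the first claim. Now take $v=\Phi_s(b;d)$, whose squared norm is $\|d\|^2+\|O_sb\|^2$. This shows that the linear map $\theta\mapsto(\Pi\Phi_j\theta)_j$ has least singular value at least $1/P$. The same holds for its $\ell$th tensor power, and (A3) gives the second claim. ∎

**Lemma 8.2** (Principal minors). *For every $J\subseteq[p]$, we have $\mathbb E_\zeta\log\det R_{\ell+1}(\zeta)_{J,J}\ge-|J|\log P$.*

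*Proof.* Let $G(\zeta)$ consist of the columns $J$ of $F_{\ell+1}(\zeta)$. Up to zero rows, the columns of $G(0)$ are $g_i(0)\otimes g_i^{\otimes\ell}$. Lemma 8.1 and Fact 5.2 give $G(0)^*G(0)\succeq I/P$.

Let the columns of $V$ be an orthonormal basis for the range of $G(0)$, and let $\phi(\zeta)=\det(V^*G(\zeta))$. Then $\det(G^*G)\ge|\phi|^2$, with equality at $0$. Since $\phi$ is a polynomial, Jensen's formula gives $\mathbb E_\zeta\log|\phi(\zeta)|\ge\log|\phi(0)|$. ∎

**Proposition 8.3** (The worst case). *Every $\Lambda$-regular system has $\sigma\ge\Lambda^{-O(\log2p)}$.*

*Proof.* Choose $P_0=\Lambda^{O(1)}$ so that $F=F_{\ell+1}/P_0$ has norm at most one on the circle. Let $F_J$ denote its columns $J$. By Lemma 8.2, there is $a=\Lambda^{-O(1)}\le1$ such that
$$\mathbb E_\zeta\log\det(F_J^*F_J)\ge|J|\log a\quad\text{for all }J.$$

Fix $\omega$ and a unit vector $c\in\mathbb C^p$. Order the coordinates so that $|c_1|\ge\dots\ge|c_p|$, and put $c_{p+1}=0$. Define
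$$\varrho(\zeta)=\|F(\zeta)\operatorname{diag}(c)F(\omega/\zeta)^\top\|_F,\qquad\bar\varrho^2=\mathbb E_\zeta\varrho(\zeta)^2,\qquad\mu_j=|c_1\cdots c_j|^{1/j}.$$
By (5), $\bar\varrho^2=c^*R_\nu(\omega)c/P_0^4$.

Take $J=[j]$. The matrix $F_J(\zeta)\operatorname{diag}(c_J)F_J(\omega/\zeta)^\top$ has operator norm at most $\varrho(\zeta)+|c_{j+1}|$. Multiplying its $j$ largest singular values gives
$$\mu_j^j\,\det(F_J^*F_J)(\zeta)^{1/2}\,\det(F_J^*F_J)(\omega/\zeta)^{1/2}\le(\varrho(\zeta)+|c_{j+1}|)^j.$$
Take logarithms, average over $\zeta$, and use concavity of the logarithm. We obtain
$$a\mu_j\le\bar\varrho+|c_{j+1}|\qquad(1\le j\le p).\tag{6}$$

Let $j_*$ be the least $j\ge1$ with $|c_{j+1}|\le\bar\varrho$. For $j<j_*$, (6) gives $|c_{j+1}|\ge a\mu_j/2$, and hence $\mu_{j+1}\ge(a/2)^{1/(j+1)}\mu_j$. Applying (6) at $j_*$ gives
$$\bar\varrho\ge(a/2)\mu_{j_*}\ge(a/2)^{1+1/2+\dots+1/j_*}|c_1|\ge(a/2)^{1+\ln p}/\sqrt p.\qquad∎$$

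**Proposition 8.4** (The polynomial cases). *Under (Z1) or (Z2), $\sigma\ge1/P$.*

*Proof.* Assume (Z1) and fix $c\in\mathbb C^p$. Write
$$(v_0;\dots;v_k)=\zeta_0^kF_1(1/\zeta_0)c=\Pi\sum_j\zeta_0^{k-j}\Phi_j(Bc;Dc).$$
Applying $\Pi$ adds a vector of the form $O_{k+1}x$. So $v_0,\dots,v_k$ are the noiseless outputs under the inputs $\zeta_0^tc$, started from some $x\in\mathbb C^n$. Therefore
$$v_0=Cx+Dc,\qquad v_{t+1}-\zeta_0v_t=CA^t\big((A-\zeta_0I)x+Bc\big).$$
Observability and (Z1) give $\|c\|\le P\|v\|$. Since $F_1$ is $P$-Lipschitz, $R_1(\zeta)\succeq I/P$ on an arc of measure $1/P$.

By (5), $R_{\nu-1}(\omega)_{ii}$ is the average of $\prod_aR_1(\zeta_a)_{ii}$ over $\zeta_1\cdots\zeta_{\nu-1}=\omega$. Each $\zeta_a$ is uniform, and Jensen's formula gives $\mathbb E_\zeta\log R_1(\zeta)_{ii}\ge\log\|g_i(0)\|^2$. By convexity of the exponential, $R_{\nu-1}(\omega)_{ii}\ge1/P$ for all $\omega$. Now apply Fact 5.2 to (5) with $j=1$ and $j'=\nu-1$.

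Assume (Z2). Here we use the extreme lag, as in classical cumulant methods [GIM89]. For some $x$ we have $g_i(k)=(d_i-Cx;\,O_k(b_i-Ax))$, so $\|g_i(k)\|\ge1/P$. In the blocks of $F_\nu$ with $t_2=k$, only $t=0$ contributes. These blocks form the columns $g_i(0)\otimes g_i(k)\otimes g_i^{\otimes2\ell}$. Their Gram matrix is at least $I/P$ by Lemma 8.1 and Fact 5.2. ∎

## 9 From Cumulants to System Parameters

Pad $h_i$ with zeros to a sequence indexed by $\mathbb Z/(2q+1)$, and let $v_{i\tau}$ be its cyclic shift by $\tau$. For $2\nu<j\le r$, define
$$\mathcal T_j=\sum_{i,\tau}\kappa_{j,i}\,v_{i\tau}^{\otimes j}.$$

**Lemma 9.1.** *In the setting of Proposition 7.2, step 3 estimates every $\mathcal T_j$ to entrywise error $(\Lambda q)^{O(1)}\sqrt\eta$ with probability $0.97$.*

*Proof.* Gaussian cumulants of order above two vanish, so
$$\operatorname{cum}(Z_{t_1},\dots,Z_{t_j})=\sum_i\kappa_{j,i}\sum_{\tau\in\mathbb Z}h_i(t_1-\tau)\otimes\dots\otimes h_i(t_j-\tau).$$
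Given $j$ residues modulo $2q+1$, choose nonnegative representatives with $|t_a-t_1|\le q$. If $t_1-\tau\in[0,q]$, then $t_a-\tau\in[-q,2q]$. A number in this range is congruent to an element of $[0,q]$ only if it lies in $[0,q]$. So the displayed cumulant is exactly the corresponding block of $\mathcal T_j$.

Each coordinate of $Z_t$ has $2r$th moment at most $(\Lambda q)^{O(1)}$, and cumulants are fixed polynomials in moments. It therefore suffices to estimate the mean of each product of at most $r$ coordinates of $Z_t,\dots,Z_{t+2q}$. We average the corresponding product of clipped coordinates of $\hat Z$ over $t<T-2q$. Let $\Gamma=\eta^{-1/(2r)}$ be the clipping level. There are three errors.

- Replacing $\hat Z$ by $Z$ changes the average by $O(\Gamma^r\eta)=O(\sqrt\eta)$, by Proposition 7.2(c).
- Clipping changes the expectation by at most $(\Lambda q)^{O(1)}\Gamma^{-r}$, by the moment bound.
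- Products more than $3q$ steps apart are independent, so their average has variance at most $(\Lambda q)^{O(1)}/T$.

Chebyshev's inequality and a union bound over the $(\Lambda q)^{O(1)}$ products finish the proof. ∎

*Proof of Theorem 6.1.* **Decomposition.** Applying $\Pi$ in every time block is a contraction that maps $v_{i\tau}$ to the cyclic shift of $g_i$. The Gram matrix of the $\nu$th tensor powers of these shifts is block circulant. Since $k\le q$, its Fourier blocks are the matrices $R_\nu(\omega)$ with $\omega^{2q+1}=1$. Hence the matrix with columns $v_{i\tau}^{\otimes\nu}$ has least singular value at least $\sigma$.

Reshape and concatenate the $\mathcal T_j$ to form
$$\sum_{i,\tau}v_{i\tau}^{\otimes\nu}\otimes v_{i\tau}^{\otimes\nu}\otimes\psi_{i\tau},\qquad\psi_{i\tau}=\bigoplus_{j=2\nu+1}^r\kappa_{j,i}v_{i\tau}^{\otimes(j-2\nu)}.$$
We have $1\le\|v_{i\tau}\|\le P$. The angle $\phi$ between two different vectors $v_{i\tau},v_{i'\tau'}$ satisfies $P(1-\cos^{2\nu}\phi)\ge\sigma^2$, so $\sin\phi\ge\sigma/P$. A summand with $|\kappa_{j,i}|\ge1/\Lambda$ then shows that $\operatorname{dist}(\psi_{i\tau},\mathbb R\psi_{i'\tau'})\ge\sigma/P$.

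Thus Theorem 5.3 applies with $\Theta=(\Lambda q)^{O(1)}/\sigma$. Since $q\le P\log(1/\eta)$, a choice $\eta=(\epsilon'\sigma/\Lambda)^{O(1)}$ in Lemma 9.1 recovers every rank-one term to error $\epsilon'$. Each term has norm at least $1/\Lambda$. Flatten it along one copy of $v_{i\tau}$ and take the top singular vector. This gives $\pm v_{i\tau}/\|h_i\|$ to error $P\epsilon'$.

**Alignment.** Choose $\gamma=\Lambda^{-O(1)}$ with $2\gamma\le1/\|h_i\|$ for all $i$, and take $\epsilon'$ so that the error above is less than $\gamma$. Keep a component if its block at time $0$ has norm at least $\gamma$ and its blocks at times $-q,\dots,-1$ all have norm less than $\gamma$.

Since $\|h_i(0)\|=1$, the shift $\tau=0$ passes. The shifts $-q,\dots,-1$ fail the second test, and the shifts $1,\dots,q$ fail the first. So exactly one component remains for each input.

Its block at time $k$ approximates a multiple of $\Phi_k\theta_i$, the $i$th column of $(X_0;\dots;X_k)$. Rescale this block so that its first $m$ entries have unit norm. Up to one signed permutation of the inputs, which we now absorb into $B$ and $D$, we obtain $\hat X_0,\dots,\hat X_{2s}$ with error $P\epsilon'$.

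**Realization** [HK66]. Form the block matrices $\hat H=[\hat X_{a+b-1}]$ and $\hat H^+=[\hat X_{a+b}]$, with $a,b\in[s]$. They approximate $O_sQ_s$ and $O_sAQ_s$. Let $\hat U,\hat V$ contain the top $n$ left and right singular vectors of $\hat H$, and let $\hat\Sigma=\hat U^\top\hat H\hat V$. Output $\hat D=\hat X_0$ and
$$\hat A=\hat U^\top\hat H^+\hat V\hat\Sigma^{-1},\qquad\hat B=\hat U^\top(\hat X_1;\dots;\hat X_s),\qquad\hat C=(\hat X_1,\dots,\hat X_s)\hat V\hat\Sigma^{-1}.$$
For $\epsilon'\le1/P$, both $\hat\Sigma$ and $\hat U^\top O_sQ_s\hat V$ have least singular value at least $\Lambda^{-2}/2$. So $U=\hat U^\top O_s$ satisfies $\|U\|,\|U^{-1}\|\le P$.

With $\hat U,\hat V$ held fixed, substituting the exact Markov parameters into the three formulas gives $UAU^{-1}$, $UB$ and $CU^{-1}$. The substitution changes each formula by at most $P\epsilon'$. Taking $\epsilon'=\epsilon/P$ gives an $\epsilon$-accurate estimate.

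The failure probability is at most $0.04$, and the total cost is $(\Lambda/(\epsilon\sigma))^{O(1)}$. The algorithm sets its parameters using the lower bound on $\sigma$ from Proposition 8.3 or Proposition 8.4. ∎

## 10 Sample Complexity Lower Bound

**Theorem 10.1.** *There is a constant $c_0>0$ such that the following holds for all large $p_0$ and all $\Lambda\ge p_0^6$. There are two $\Lambda$-regular systems with the same dimensions, with $m=p\le p_0$, $D=I$ and $A$ nilpotent. Every estimator that sees $T\le\Lambda^{c_0\log p_0}$ outputs fails to be $0.1$-accurate with probability at least $0.45$ on one of them.*

Set $L=\lfloor\frac12\ln(p_0/10)\rfloor$ and $K=\Lambda^{1/15}$. Then $K\ge2^L$ and $p_0\le K^{2.5}$. The observation noise will have standard deviation $K^5$. For a signed measure $\pi$ on a Euclidean space, write
$$\|\pi\|_*=\|\pi*\mathcal N(0,K^{10}I)\|_{L^1}.$$

**Lemma 10.2** (Interpolation with decaying weights). *There are nodes $1=\rho_0<\dots<\rho_L\le K^4$ and weights $a_j$ with $\sum_j|a_j|\le2$ and $|a_j|\le K^{-1-\ln j}$ for $j\ge1$, such that the following holds. For every vector $v$ and unit vector $e$, the measure $\delta_v-\sum_ja_j\delta_{v+\rho_je}$ has zero first moment and $\|\cdot\|_*$-norm at most $K^{-L}$.*

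*Proof.* Take $\rho_j=4^jK^{2-1/j}$ for $j\ge1$. Let $a_j=\prod_{i\ne j}\rho_i/(\rho_i-\rho_j)$ be the Lagrange weights for evaluation at zero. Consecutive nodes have ratio at least $4$, and $\prod_{i\ge1}(1-4^{-i})\ge2/3$. So $|a_0|\le3/2$, and for $j\ge1$,
$$|a_j|\le\frac94\prod_{i<j}\frac{\rho_i}{\rho_j}\le\frac94\,4^{-j}K^{-1-\sum_{i=1}^{j-1}1/i}.$$
Both bounds on the weights follow.

The weights reproduce polynomials of degree at most $L$, so the first moment vanishes. Let $\varphi$ be the Gaussian density. Its $j$th derivative along $e$ has $L^1$ norm at most $\sqrt{j!}\,K^{-5j}$. Taylor expansion of $x\mapsto\varphi(\cdot-v-xe)$ to order $L$ bounds the norm of the measure by $\sum_j|a_j|(\rho_j/K^5)^{L+1}\le2K^{-L-1}$. ∎

*Proof of Theorem 10.1.* **The responses.** Put $s=L+2$. Our vectors are indexed by an output coordinate and a time in $[-s,s]$. Let $v_\pm$ be supported on the first output coordinate, with value $1$ at time $0$ and $\pm1$ at time $1$.

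We grow two trees whose roots are $v_+$ and $v_-$, with weights $1$ and $-1$. Consider a node at depth $d$ with vector $v$ and weight $c$. If $|c|<K^{-L}$, it is a leaf. Otherwise we *expand* it:

- Allocate a new output coordinate, and let $e$ be the unit impulse in that coordinate at time $-d-1$.
- Record an *atom* $v+e$ with weight $ca_0$.
- Create children $v+\rho_je$ with weights $ca_j$, for $1\le j\le L$.

Weights shrink by a factor of at least $K$ per level, so expanded nodes have depth at most $L$. Every vector has squared norm at most $2+(L+1)K^8\le K^{10}$.

To count the expanded nodes, let $\chi=2/\ln K$. Then $\sum_{j\ge1}|a_j|^\chi\le e^{-2}\sum_jj^{-2}\le1/2$. So the sum of $|c|^\chi$ over all nodes is at most $4$. Each expanded node contributes at least $e^{-2L}$, so their number $E$ is at most $4e^{2L}$.

Denote the atoms by $v_1,\dots,v_E$ and their weights by $c_i\in[-2,2]$. The measure
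$$\pi=\delta_{v_+}-\delta_{v_-}-\sum_ic_i\delta_{v_i}$$
is a sum of $E$ interpolation errors, with coefficients at most one in absolute value, and at most $LE$ weighted leaves. With $\Delta=(L+1)EK^{-L}\le K^{4-L}$, Lemma 10.2 gives
$$\|\pi\|_*\le\Delta,\qquad\Big\|\int v\,d\pi(v)\Big\|\le K^5\Delta.\tag{7}$$

**The two systems.** All inputs are centered Poisson variables. System $\pm$ has three kinds of input.

- One input has response $v_\pm$ and rate $1$.
- For each atom, one input has rate $2\mp c_i/2$. Its response is $v_i$, shifted to start at time zero.
- For each of the $E+1$ output coordinates used so far, one auxiliary input has rate $1$. Its response is a unit impulse in a new coordinate at time $0$, plus a unit impulse in the given coordinate at time $s$.

Take $w_t=0$ and $z_t\sim\mathcal N(0,K^{10}I)$. Each response starts with a unit impulse in its own coordinate. Hence $D=I$ and $m=p=2(E+1)\le p_0$, and (A3) holds. All rates lie in $[1,3]$, and every Poisson cumulant of order at least two equals the rate. So (A4) holds.

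All responses end by time $s$, and $X_1,\dots,X_s$ are supported on the first $E+1$ rows. Use a state with $s$ blocks in $\mathbb R^{E+1}$ and dynamics
$$x_{t+1}^{(j)}=x_t^{(j+1)}+X_ju_t,\qquad x_t^{(s+1)}=0,\qquad y_t=(x_t^{(1)};0)+u_t+z_t,$$
where the zero rows of $X_j$ are dropped. Then $A$ is nilpotent and $O_s^\top O_s=O_{2s}^\top O_{2s}=I$. The auxiliary inputs give $Q_sQ_s^\top\succeq I$.

Start in the stationary distribution. We have $\|B\|_F^2\le pK^{10}$ and $\mathbb E\|x_0\|^2\le3spK^{10}\le\Lambda$. So both systems are $\Lambda$-regular.

**The outputs are close.** Let $\mu_\pm$ put mass equal to each input's rate on its unshifted response. Then $\mu_+-\mu_-=\pi$. Delaying an i.i.d. input does not change its law, so the output is distributed as
$$z+\sum_{\tau\in\mathbb Z}S^\tau(V_\tau-\mathbb EV_\tau),$$
where the $V_\tau$ are i.i.d. compound Poisson vectors with intensity $\mu_\pm$.

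Write $\mu(1)$ for total mass. The compound Poisson law with intensity $\mu$ is the convolution exponential of $\mu-\mu(1)\delta_0$. Along the segment from $\mu_-$ to $\mu_+$, its derivative is $\pi-\pi(1)\delta_0$ convolved with a probability measure. Since $|\pi(1)|\le\|\pi\|_*$, the two laws of $V_\tau$ are within $2\Delta$ in $\|\cdot\|_*$. By (7), centering adds at most $\Delta$.

Only $T+2s$ values of $\tau$ affect the observations. Switch them from one system to the other, one at a time. At each switch, the observations are a function of $S^\tau(V_\tau-\mathbb EV_\tau)+z|_{[\tau-s,\tau+s]}$ and of variables independent of it. The total variation distance between the two trajectories is therefore at most $\frac32(T+2s)\Delta$. For large $p_0$, this is below $0.1$ whenever $T\le K^{L/2}=\Lambda^{L/30}$.

**The parameters are far apart.** Let $\mathbf e_1$ be the first output coordinate vector. The first input has $d_1=\mathbf e_1$ and $Cb_1=\pm\mathbf e_1$, with $\|b_1\|=\|C\|=1$. In a $0.1$-accurate estimate, exactly one index $i$ has $|\hat D_{1i}|>1/2$. Up to a common sign, $\hat D_{1i}$ is within $0.1$ of $1$ and $(\hat C\hat B)_{1i}$ is within $0.21$ of $\pm1$. The sign of their product thus identifies the system. Any test between the two systems errs with probability at least $0.45$ on one of them. ∎
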